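\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dlo}{\underline{d}}
\newcommand{\dhi}{\overline{d}}
\newcommand{\Tmax}{T_{\max}}

\begin{document}

\title[Reversible reactions of arbitrary order]{Global classical solutions for reversible\\ chemical reactions of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mass action reaction-diffusion system of one reversible reaction in a bounded domain. If the reaction changes the number of molecules, we prove that classical solutions are global and uniformly bounded, and that they converge exponentially to the positive equilibrium when all species are initially present. There is no restriction on the order of the reaction, the number of species, the space dimension, the size of the data or the ratios of the diffusivities, which may also depend on the respective concentration. For reactions preserving the number of molecules, the same holds if the equilibrium constant lies outside a compact interval that is independent of the data. The proof converts the entropy inequality into a family of two-field problems for a content and a pressure, whose stability requires no derivative of the data.
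\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

Chemical species that diffuse in a vessel and undergo a reversible reaction
\begin{equation}
\label{E:reaction}
\alpha_1 \mathcal A_1+\dots+\alpha_n \mathcal A_n \;\rightleftharpoons\; \beta_1 \mathcal A_1+\dots+\beta_n \mathcal A_n
\end{equation}
are described, according to the law of mass action, by the equations
\begin{equation}
\label{E:intro-system}
\partial_t u_i-\Div(d_i\nabla u_i)=(\beta_i-\alpha_i)\Big(k_+\prod_j u_j^{\alpha_j}-k_-\prod_j u_j^{\beta_j}\Big).
\end{equation}
It is a long-standing question whether smooth solutions exist for all times when the diffusivities $d_i$ differ, see the survey \cite{Pierre}. Control of the total mass alone does not prevent blow-up \cite{PierreSchmitt}. For reactions of general order, only renormalized solutions are known to exist globally \cite{Fischer}, and their reaction terms are not known to be integrable.

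In this paper we answer the question affirmatively for every reaction that changes the number of molecules, that is, whenever
\begin{equation}
\label{E:sigma}
\sigma:=\sum_{i=1}^n(\beta_i-\alpha_i)\neq0 .
\end{equation}
For $\sigma=0$ we obtain the same answer if $|\log(k_+/k_-)|$ exceeds a threshold that does not depend on the initial data. We do not settle the remaining case, in which $\sigma=0$ and $k_+/k_-$ is of moderate size.

To our knowledge, previous results for large data and arbitrary constant diffusivities require a low order or a special form of the reaction. Quadratic reactions are covered in every dimension by Caputo, Goudon and Vasseur \cite{CGV}, Souplet \cite{Souplet} and Fellner, Morgan and Tang \cite{FMT}, see also \cite{BDD2}. Cubic ones are covered in one dimension \cite{GoudonVasseur}. If one side of \eqref{E:reaction} has order one, the duality method of Hollis, Martin and Pierre \cite{HMP} and Morgan \cite{Morgan} applies. Bouton, Desvillettes and Dietert \cite{BDD} allow one side of order two in dimension at most four. Laamri \cite{Laamri} treats $\alpha\mathcal A+\beta\mathcal B\rightleftharpoons\gamma\mathcal C$ if $\alpha+\beta<\gamma$ or if $\gamma$ is close to one. Other results need nearly equal diffusivities, see e.g.\ \cite{CDF}. None of these covers, for instance, $2\mathcal A+2\mathcal B\rightleftharpoons3\mathcal C$ with general diffusivities in three dimensions.

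Our approach borrows the viewpoint of Kreuzer and Zanotti \cite{KZ} on the quasi-static Biot's equations. They regard the fluid content $m$ and the pressure $p$ as independent unknowns, linked by an algebraic constitutive equation. They control only the sum $\partial_tm-\Delta p$, not its two terms, and they test it with $(-\Delta)^{-1}m$. The resulting stability estimate is uniform in the time horizon and tolerates a defect in the constitutive equation that is merely square integrable.

The main step is to find a content and a pressure for \eqref{E:intro-system} with a small defect. We construct one such pair for each level $\lambda\gg1$ of the concentrations, by splitting the entropy density as
\begin{equation}
\label{E:splitting}
\sum_j u_j\log u_j=\log\lambda\,\sum_j u_j+\sum_j u_j\log\frac{u_j}{\lambda}.
\end{equation}
Near the level $\lambda$, the entropy inequality therefore says that no molecules are produced, up to a relative error of order $1/\log\lambda$. By \eqref{E:sigma}, the production of molecules is a positive multiple of the production of one particular species. That species is thus a subsolution of its own diffusion equation, up to a defect that is rough but small. Summing over all levels yields bounds in every Lebesgue space with finite exponent.

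\subsection*{Contribution} We prove global existence and uniform boundedness (Theorem~\ref{T:main}) and convergence to equilibrium (Theorem~\ref{T:equilibrium}). The diffusivities $d_i=d_i(u_i)$ may be any smooth functions with positive upper and lower bounds. The underlying integral estimates are independent of time and of the speed of the reaction. We also obtain a criterion for general systems (Theorem~\ref{T:general}) that extends the one of \cite{Morgan}.

\subsection*{Organization} Section~\ref{S:setting} introduces the equations and their two-field formulation, and Section~\ref{S:stability} analyzes the stability of the latter. Section~\ref{S:global} contains the existence results. Section~\ref{S:equilibrium} concerns the behavior for large times.

\subsection*{Notation} We set $\Omega_T:=\Omega\times(0,T)$. For $v\in[0,\infty)^n$ we write $|v|:=\sum_jv_j$ and $v^\alpha:=\prod_jv_j^{\alpha_j}$, with $0^0:=1$. The measure and the indicator function of a set $D$ are $|D|$ and $\chi_D$. The relation $a\lesssim b$ stands for $a\le Cb$, and $a\eqsim b$ for $a\lesssim b\lesssim a$. The dependence of the constants is specified in each statement.

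\section{Reaction-diffusion equations and two-field formulation}
\label{S:setting}

This section fixes the assumptions, isolates the structure that we exploit and derives the auxiliary problems.

\subsection{The equations}
Let $\Omega\subseteq\R^N$, $N\ge1$, be a bounded domain with smooth boundary and outward normal $\mathsf n$. For $i=1,\dots,n$ we consider
\begin{equation}
\label{E:system}
\begin{alignedat}{2}
\partial_tu_i-\Div(d_i(u_i)\nabla u_i)&=f_i(u)\qquad&&\text{in }\Omega\times(0,\infty),\\
\partial_{\mathsf n}u_i&=0&&\text{on }\partial\Omega\times(0,\infty),\\
u_i(0)&=u_{0,i}&&\text{in }\Omega .
\end{alignedat}
\end{equation}
The following assumptions are in force throughout. The data $u_{0,i}$ are nonnegative and belong to $W^{1,q_0}(\Omega)$ for some $q_0>\max\{N,2\}$. The diffusivities $d_i:[0,\infty)\to\R$ are smooth, with
\[
0<\dlo\le d_i\le\dhi<\infty .
\]
The map $f:[0,\infty)^n\to\R^n$ is locally Lipschitz, satisfies $f_i(v)\ge0$ if $v_i=0$, and obeys $|f_i(v)|\le C(1+|v|)^r$ for some $r\ge1$.

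The reaction \eqref{E:reaction} corresponds to
\begin{equation}
\label{E:mass-action}
f(v)=\nu R(v),\qquad R(v):=k_+v^\alpha-k_-v^\beta,\qquad \nu:=\beta-\alpha\ne0,
\end{equation}
with $k_\pm>0$ and $\alpha_i,\beta_i\in\{0\}\cup[1,\infty)$. A species may occur on both sides. We call $\kappa:=k_+/k_-$ the equilibrium constant and recall that $\sigma=\sum_i\nu_i$.

We use two classical results. First, \eqref{E:system} has a unique maximal solution
\[
u\in C^0([0,\Tmax);W^{1,q_0}(\Omega)^n)\cap C^{2,1}(\overline\Omega\times(0,\Tmax))^n .
\]
It is nonnegative and, since the diffusion is diagonal, it is unbounded if $\Tmax<\infty$; see \cite[Sections~14--15]{Amann} and \cite{BotheRolland}.

Second, we use the De Giorgi--Nash--Moser estimates \cite[Chapter~VI]{Lieberman}. For $\zeta=(x,t)\in\Omega\times(-\infty,T)$ and $\varrho>0$, define
\[
Q_\varrho(\zeta):=\{(y,\tau)\in\Omega\times(-\infty,T)\mid \operatorname{dist}(x,y)<\varrho,\ |t-\tau|<\varrho^2\}.
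\]
These are the balls of the parabolic distance, and $|Q_\varrho|\eqsim\varrho^{N+2}$ for $\varrho\le5$, uniformly in $T$. We write $[w]_Q:=(|Q|^{-1}\int_Qw^2)^{1/2}$. Let $w$ be a weak solution with finite energy of $\partial_tw-\Div(a\nabla w)=\phi$, with no-flux boundary condition and measurable $\dlo\le a\le\dhi$. If $\phi\le0$ in $Q_\varrho(\zeta)$ and $\varrho\le1$, then
\begin{equation}
\label{E:Moser}
\operatorname*{ess\,sup}_{Q_{\varrho/2}(\zeta)}w\le C_0\,[w]_{Q_\varrho(\zeta)},
\end{equation}
where $C_0$ depends only on $\Omega,\dlo,\dhi$. Moreover, there is $\gamma>0$ such that, if the equation holds in $W=\Omega\times(t-\tau,t)$, then
\begin{equation}
\label{E:Holder}
\|w\|_{C^\gamma(\overline\Omega\times[t-\tau/2,t])}\lesssim\|w\|_{L^2(W)}+\|\phi\|_{L^{N+3}(W)},
\end{equation}
with a constant depending only on $\Omega,\dlo,\dhi,\tau$.

\subsection{A structural condition}
Let $\theta_{ij},\mu_j\in\R$, $K\ge0$, $\eta_*\in(0,1]$ and $\lambda_*\ge1$ be given. We say that $f$ satisfies \eqref{E:H} if, for every $i$ and every $\lambda\ge\lambda_*$, there is $\eta\in[0,\eta_*]$ such that
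\begin{equation}
\label{E:H}\tag{H}
f_i(v)+\eta\sum_{j=1}^nf_j(v)\Big(\log\frac{v_j}{\lambda}+\mu_j\Big)\le\sum_{j<i}\theta_{ij}f_j(v)+K(1+|v|)
\end{equation}
for all $v\in(0,\infty)^n$. We shall need this with $\eta_*$ small. The next lemma is the precise form of the observation \eqref{E:splitting}.

\begin{lemma}[Structure of one reversible reaction]
\label{L:structure}
Let $f$ be as in \eqref{E:mass-action} and let $\eta_*\in(0,1]$. Assume that $\sigma\ne0$, or that $\sigma=0$ and $\eta_*|\log\kappa|\ge\max_i|\nu_i|$. After a renumbering of the species, \eqref{E:H} holds with $K=0$, $\mu=0$, $\theta_{i1}=\nu_i/\nu_1$ and $\theta_{ij}=0$ for $j>1$. The level $\lambda_*$ depends only on $\nu,\kappa,\eta_*$.
\end{lemma}

\begin{proof}
The rate $R(v)=k_-v^\alpha(\kappa-v^\nu)$ has the sign of $\log\kappa-\log v^\nu$. Hence
\begin{equation}
\label{E:sign}
\sum_jf_j(v)\log\frac{v_j}{\lambda}=R(v)\big(\log v^\nu-\sigma\log\lambda\big)\le R(v)L,\qquad L:=\log\kappa-\sigma\log\lambda .
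\end{equation}
If $\sigma\neq0$, some $\nu_i$ has the sign of $\sigma$. If $\sigma=0$, both signs occur among the $\nu_i$, so some $\nu_i$ has the sign of $-\log\kappa$. In either case we number that species first. For all sufficiently large $\lambda$ we then have $\eta:=-\nu_1/L\in(0,\eta_*]$, and \eqref{E:sign} gives \eqref{E:H} for $i=1$. For $i>1$ we take $\eta=0$ and use $f_i=(\nu_i/\nu_1)f_1$.
\end{proof}

\subsection{Two-field formulation}
Let $\varphi\in C^1(\R)$ satisfy $\varphi(0)=0$ and $\dlo\le\varphi'\le\dhi$. Given $g,h,\ell\in L^2(\Omega_T)$, we look for $z\in L^2(\Omega_T)$ such that the \emph{content} $m$ and the \emph{pressure} $p$, defined by
\begin{subequations}
\label{E:two-field}
\begin{equation}
\label{E:constitutive}
m=z+g,\qquad p=\varphi(z)+h,
\end{equation}
satisfy the balance law
\begin{equation}
\label{E:balance}
\partial_tm-\Delta p=\ell,\qquad\partial_{\mathsf n}p=0,\qquad m(0)=0 .
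\end{equation}
\end{subequations}
We call $g$ and $h$ the \emph{defects}. Neither $\partial_tm$ nor $\nabla p$ is required to be a function. Instead, with $H^2_{\mathsf n}:=\{w\in H^2(\Omega)\mid\partial_{\mathsf n}w=0\}$, we understand \eqref{E:balance} as
\begin{equation}
\label{E:integrated}
\psi:=\int_0^tp\in L^2(0,T;H^2_{\mathsf n})\qquad\text{and}\qquad m=\Delta\psi+\int_0^t\ell .
\end{equation}
We apply this with $\varphi_i(z):=\int_0^zd_i(|w|)\,dw$, so that the diffusion term in \eqref{E:system} is $\Delta\varphi_i(u_i)$.

\begin{lemma}[Content and pressure at level $\lambda$]
\label{L:pair}
Assume \eqref{E:H} and let $u\in C^{2,1}(\overline{\Omega_T})^n$ be a nonnegative solution of \eqref{E:system}. Set
\begin{equation}
\label{E:M0-F}
M_0:=1+\max_{\overline\Omega}|u(0)|,\qquad F:=K\int_0^t(1+|u|).
\end{equation}
For every $i$ and every $\lambda\ge\max\{\lambda_*,M_0\}$, the function $z=u_i$ solves \eqref{E:two-field} with $\varphi=\varphi_i$, some $\ell\le0$, and defects such that
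\begin{equation}
\label{E:defect}
|g|+|h|\le C_1\Big(M_0+\eta_*\lambda+F+\sum_{j<i}u_j+\eta_*\lambda^{-1/2}|u|^{3/2}\chi_{\{|u|>\lambda\}}\Big).
\end{equation}
The constant $C_1\ge1$ depends only on $n,\dhi,\theta_{ij},\mu_j$.
\end{lemma}

\begin{proof}
For $\delta\in(0,1]$ and $z\ge0$, define
\[
b_j(z):=\log\frac{z+\delta}{\lambda}+\mu_j,\qquad E_j(z):=\int_0^zb_j,\qquad P_j(z):=\int_0^zd_j\,b_j .
\]
The chain rule gives
\begin{equation}
\label{E:chain}
\partial_tE_j(u_j)-\Delta P_j(u_j)=b_j(u_j)f_j(u)-d_j(u_j)\frac{|\nabla u_j|^2}{u_j+\delta}.
\end{equation}
With $\eta$ from \eqref{E:H}, let
\[
\widetilde m:=u_i-\sum_{j<i}\theta_{ij}u_j+\eta\sum_jE_j(u_j),\qquad
p:=\varphi_i(u_i)-\sum_{j<i}\theta_{ij}\varphi_j(u_j)+\eta\sum_jP_j(u_j).
\]
We use \eqref{E:H} at $v=u+(\delta,\dots,\delta)$. Since $u$ is bounded on $\Omega_T$ and $f$ is locally Lipschitz, replacing $f(v)$ by $f(u)$ and $|v|$ by $|u|$ causes an error $O(\delta+\delta|\log\delta|)$, uniformly on $\Omega_T$. We fix $\delta$ so small that this error is at most $1/T$. Then \eqref{E:system} and \eqref{E:chain} yield
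\[
\partial_t\widetilde m-\Delta p\le K(1+|u|)+1/T .
\]
Thus $m:=\widetilde m-\widetilde m(0)-F-t/T$ and $p$ satisfy \eqref{E:balance} with a continuous $\ell\le0$.

It remains to bound $g=m-u_i$ and $h=p-\varphi_i(u_i)$. As $\delta\le1\le\lambda$, we have
\[
\int_0^z|b_j|\le|\mu_j|z+\int_0^{z+\lambda}\Big|\log\frac w\lambda\Big|\,dw\lesssim\lambda+\lambda^{-1/2}z^{3/2}\chi_{\{z>\lambda\}},
\]
independently of $\delta$. This controls $E_j$ and $P_j$. It also gives $|\widetilde m(0)|\lesssim M_0+\eta_*\lambda$, because $|u(0)|\le\lambda$. The estimate \eqref{E:defect} follows.
\end{proof}

\section{Stability of the two-field formulation}
\label{S:stability}

In this section we estimate the solution of \eqref{E:two-field} in terms of the size of the defects alone. All constants depend only on $\Omega,\dlo,\dhi$, and in particular not on $T$. We abbreviate $\|\cdot\|:=\|\cdot\|_{L^2(\Omega_T)}$ and extend functions on $\Omega_T$ by zero to negative times.

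Let $\mathbb Y$ be the space of all pairs $(m,p)\in L^2(\Omega_T)^2$ satisfying \eqref{E:balance} with $\ell=0$. For such pairs, the function $-\psi$ in \eqref{E:integrated} equals $(-\Delta)^{-1}m$ up to a function of time. It is the test function of \cite[Section~3.1]{KZ}.

\begin{lemma}[Inf-sup identity]
\label{L:inf-sup}
For every $d>0$, the map $(m,p)\mapsto p-dm$ is a bijection from $\mathbb Y$ onto $L^2(\Omega_T)$, and
\[
\|p-dm\|^2=\|p\|^2+d^2\|m\|^2+d\,\|\nabla\psi(T)\|_{L^2(\Omega)}^2 .
\]
\end{lemma}

\begin{proof}
We have $\int_{\Omega_T}pm=\int_{\Omega_T}\partial_t\psi\,\Delta\psi=-\frac12\|\nabla\psi(T)\|^2_{L^2(\Omega)}$. This gives the identity and the injectivity. For $e\in L^2(\Omega_T)$, the heat equation $\partial_t\psi-d\Delta\psi=e$ with $\psi(0)=0$ has a solution in $H^1(0,T;L^2(\Omega))\cap L^2(0,T;H^2_{\mathsf n})$. The pair $(\Delta\psi,\partial_t\psi)\in\mathbb Y$ is mapped to $e$.
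\end{proof}

\begin{lemma}[Well-posedness]
\label{L:well-posed}
Problem \eqref{E:two-field} has a unique solution. If $z$ and $z'$ correspond to the data $(g,h,\ell)$ and $(g',h',\ell)$, then
\begin{equation}
\label{E:stability}
\dlo\,\|z-z'\|\le2\dhi\,\|g-g'\|+\|h-h'\| .
\end{equation}
\end{lemma}

\begin{proof}
Replacing $g$ and $g'$ by $g-\int_0^t\ell$ and $g'-\int_0^t\ell$, we may assume $\ell=0$. Given $z\in L^2(\Omega_T)$, let $(m,p)\in\mathbb Y$ be determined by
\[
p-\dhi m=\varphi(z)-\dhi z+h-\dhi g,
\]
and set $\mathcal Tz:=m-g$. The solutions of \eqref{E:two-field} are exactly the fixed points of $\mathcal T$. Let $\mathcal T'$ be the corresponding map for $(g',h')$. The function $z\mapsto\varphi(z)-\dhi z$ has Lipschitz constant at most $\dhi-\dlo$, so Lemma~\ref{L:inf-sup} gives
\[
\dhi\,\|\mathcal Tz-\mathcal T'z'\|\le(\dhi-\dlo)\|z-z'\|+2\dhi\,\|g-g'\|+\|h-h'\| .
\]
Hence $\mathcal T$ is a contraction, and the fixed points satisfy \eqref{E:stability}.
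\end{proof}

\begin{lemma}[Local boundedness]
\label{L:local}
Let $z$ solve \eqref{E:two-field} with $\ell\le0$. If $g=h=0$ in $Q_\varrho(\zeta)$ and $\varrho\le1$, then \eqref{E:Moser} holds for $w=z$.
\end{lemma}

\begin{proof}
By \eqref{E:stability} and density, it suffices to consider $g,h\in C_c^\infty(\Omega_T\setminus\overline{Q_\varrho(\zeta)})$. In this case the problem
\[
\partial_tw-\Div(\varphi'(w)\nabla w)=\ell+\Delta h-\partial_tg,\qquad w(0)=0,
\]
with no-flux boundary condition, has a weak solution with finite energy, by the usual application of Schauder's fixed point theorem. Integration in time and elliptic regularity show that $w$ solves \eqref{E:two-field} in the sense of \eqref{E:integrated}. Hence $w=z$. Since $w(0)=0$, the extension by zero is a weak solution in $\Omega\times(-\infty,T)$. Its right-hand side is nonpositive in $Q_\varrho(\zeta)$, so \eqref{E:Moser} applies.
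\end{proof}

These lemmas yield the main result of the section. It concerns one level at a time, which allows us to use different defects at different levels. The proof follows the comparison technique of Caffarelli and Peral \cite{CaffarelliPeral}. We set
\[
\Lambda(z):=\sup_{t\le T}\|z\|_{L^2(\Omega\times(t-1,t))}.
\]

\begin{theorem}[Level set estimate]
\label{T:level}
There is $A\ge1$ with the following property. Let $z\ge0$ solve \eqref{E:two-field} with $\ell\le0$, and let $G:=|g|+|h|$. For all $\lambda>A\Lambda(z)$ and $\varepsilon>0$, we have
\begin{equation}
\label{E:level}
\lambda^2\,|\{z>A\lambda\}|\lesssim\varepsilon^2\int_{\{z>\lambda/2\}}z^2+\int_{\{G>\varepsilon\lambda\}}G^2 .
\end{equation}
Both $A$ and the hidden constant depend only on $\Omega,\dlo,\dhi$.
\end{theorem}

\begin{proof}
Choose $A\ge2C_0+1$ so large that $[z]_{Q_1(\zeta)}\le A\Lambda(z)$ for all $\zeta$. Let $S$ be the set of Lebesgue points of $z^2$ at which $z>A\lambda$. For $\zeta\in S$, the continuous function $\varrho\mapsto[z]_{Q_\varrho(\zeta)}$ exceeds $\lambda$ for small $\varrho$ and is below $\lambda$ at $\varrho=1$. Hence there is a ball $Q^\zeta$ with center $\zeta$ and radius less than one such that
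\[
[z]_{Q^\zeta}=\lambda,\qquad\text{and therefore}\qquad\tfrac34\lambda^2|Q^\zeta|\le\int_{Q^\zeta\cap\{z>\lambda/2\}}z^2 .
\]
By Vitali's covering lemma, the open set $O:=\bigcup_{\zeta\in S}Q^\zeta$ satisfies
\begin{equation}
\label{E:O}
\lambda^2|O|\lesssim\int_{\{z>\lambda/2\}}z^2 .
\end{equation}

We now remove the defects on $O$, which is admissible because they need no regularity. Let $z'$ solve \eqref{E:two-field} with the data $(1-\chi_O)g$, $(1-\chi_O)h$ and $\ell$. By \eqref{E:stability}, the difference $w:=z-z'$ satisfies
\begin{equation}
\label{E:w}
\|w\|^2\lesssim\int_OG^2\le\varepsilon^2\lambda^2|O|+\int_{\{G>\varepsilon\lambda\}}G^2 .
\end{equation}
Let $w^*(\zeta):=\sup_{\varrho\le1}[w]_{Q_\varrho(\zeta)}$. At almost every $\zeta\in S$, Lemma~\ref{L:local} gives
\[
z'(\zeta)\le C_0[z']_{Q^\zeta}\le C_0\big(\lambda+w^*(\zeta)\big),
\]
and we also have $|w(\zeta)|\le w^*(\zeta)$. Consequently
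\[
(2C_0+1)\lambda<z(\zeta)\le C_0\lambda+(C_0+1)w^*(\zeta),
\]
that is, $w^*(\zeta)>\lambda$. The weak type estimate for the maximal function of $w^2$ implies $\lambda^2|S|\lesssim\|w\|^2$. We conclude by \eqref{E:w} and \eqref{E:O}.
\end{proof}

\begin{remark}[Related techniques]
The monotonicity of $-\Delta\varphi$ in $H^{-1}$ goes back to Br\'ezis \cite{Brezis}. Linear estimates like \eqref{E:stability} are known as duality lemmas, see \cite{PierreSchmitt,BMM}. They were applied to the entropy inequality in \cite{DFPV}, where they bound $u_i\log u_i$ in $L^2$. For linear $\varphi$ and fixed defects, integrating \eqref{E:level} in $\lambda$ gives a version of the $L^s$ estimate of \cite{HMP}. That estimate rests on maximal regularity and does not cover nonlinear $\varphi$.
\end{remark}

\section{Global existence}
\label{S:global}

The existence results follow from one a priori estimate, which combines Lemma~\ref{L:pair} with Theorem~\ref{T:level}.

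\begin{proposition}[Higher integrability]
\label{P:integrability}
For every $s>3$ there are $\eta_*\in(0,1]$ and $C$, depending only on $s,\Omega,n,\dlo,\dhi,\theta_{ij},\mu_j$, with the following property. Assume \eqref{E:H} with this $\eta_*$, and let $u$, $M_0$ and $F$ be as in Lemma~\ref{L:pair}. For $B\ge0$, set $D:=\{\zeta\in\Omega_T\mid|u(\zeta)|\ge B\}$. Then
\begin{equation}
\label{E:integrability}
\|u\|_{L^s(D)}\le C_*+C\|F\|_{L^s(\Omega_T)} .
\end{equation}
The constant $C_*$ depends only on the quantities above and on upper bounds for $\lambda_*$, $M_0$, $B$, $|D|$ and $M_1:=\sup_{t\le T}\|u(t)\|_{L^1(\Omega)}$.
\end{proposition}

\begin{proof}
This is postponed to Section~\ref{SS:integrability}.
\end{proof}

The quantities $M_1$ and $|D|$ are controlled by the entropy. Assume that
\begin{equation}
\label{E:entropy-condition}
\sum_jf_j(v)(\log v_j+\mu_j)\le K(1+|v|)\qquad\text{for }v\in(0,\infty)^n .
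\end{equation}
We sum \eqref{E:chain} with $\lambda=1$ over $j$, integrate, and let $\delta\to0$ as in the proof of Lemma~\ref{L:pair}. Since $z\le z(\log z-1+\mu_j)+C$ for $z\ge0$, we obtain
\begin{equation}
\label{E:entropy}
\|u(t)\|_{L^1(\Omega)}+\sum_j\int_{\Omega_t}\big|\nabla\sqrt{u_j+1}\big|^2\lesssim1+K\int_{\Omega_t}(1+|u|),
\end{equation}
with a constant depending only on $\Omega,n,\dlo,\mu$ and $M_0$.

\begin{theorem}[One reversible reaction]
\label{T:main}
Let $f$ be as in \eqref{E:mass-action}. There is $\kappa_*>1$, depending only on $\Omega,\alpha,\beta,\dlo,\dhi$, such that the following holds. If
\begin{equation}
\label{E:main-assumption}
\sigma\ne0\qquad\text{or}\qquad\kappa\notin[\kappa_*^{-1},\kappa_*],
\end{equation}
then, for all initial data, the solution of \eqref{E:system} is global and
\[
\sup_{t\ge0}\|u(t)\|_{L^\infty(\Omega)}<\infty .
\]
If $\sigma\ne0$, then for every $s<\infty$ the quantity $\sup_{t\ge0}\|u\|_{L^s(\Omega\times(t,t+1))}$ has a bound that depends on $k_+$ and $k_-$ only through $\kappa$.
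\end{theorem}

\begin{proof}
We move the origin of time to a small positive time, up to which $|u|\le1+\max|u_0|$. We may then assume $u\in C^{2,1}(\overline{\Omega_T})^n$ for every $T<\Tmax$.

Let $r:=\max\{|\alpha|,|\beta|\}$ and $s:=r(N+3)$. Let $\eta_*$ be the smallest of the constants that Proposition~\ref{P:integrability} provides for the coefficients in Lemma~\ref{L:structure}, over the finitely many numberings with $\nu_1\ne0$. Define $\kappa_*$ by $\eta_*\log\kappa_*=\max_i|\nu_i|$. By \eqref{E:main-assumption} and Lemma~\ref{L:structure}, Proposition~\ref{P:integrability} applies with $F=0$.

By \eqref{E:sign} with $\lambda=1$, condition \eqref{E:entropy-condition} holds with $K=0$ for any $\mu$ such that $\mu\cdot\nu=-\log\kappa$. Hence \eqref{E:entropy} bounds $M_1$ independently of $T$. In particular, the spatial means of $w_j:=\sqrt{u_j+1}$ are bounded by some $C_2$ independent of $T$. Poincar\'e's inequality and \eqref{E:entropy} give
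\[
|\{w_j\ge C_2+1\}|\lesssim\int_{\Omega_T}|\nabla w_j|^2\lesssim1 .
\]
Thus $|D|$ is bounded independently of $T$ for $B:=n(C_2+1)^2$. Proposition~\ref{P:integrability} now yields
\begin{equation}
\label{E:uniform}
\int_0^{\Tmax}\!\!\int_\Omega|u|^s\chi_{\{|u|\ge B\}}\le C_*^s .
\end{equation}
Therefore $u$ is bounded in $L^s$, and $f(u)$ in $L^{N+3}$, uniformly over all time intervals of length at most one. By \eqref{E:Holder}, $u$ is bounded in $\Omega\times(0,\Tmax)$, and so $\Tmax=\infty$.

If $\sigma\ne0$, Lemma~\ref{L:structure} holds for every $\eta_*$, so that \eqref{E:uniform} holds for every $s>3$. The rate constants enter $B$ and $C_*$ only through $\kappa$.
\end{proof}

The same argument applies to other systems. In the presence of an entropy, the total production $\sum_jf_j$ may be added to the right-hand side of the usual triangular structure condition.

\begin{theorem}[General criterion]
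\label{T:general}
Assume that there are $\theta_{ij}\in\R$, $\theta_i\ge0$ and $K\ge0$ such that, for all $i$ and $v\in[0,\infty)^n$,
\begin{equation}
\label{E:triangular}
f_i(v)\le\sum_{j<i}\theta_{ij}f_j(v)+\theta_i\sum_{j=1}^nf_j(v)+K(1+|v|).
\end{equation}
Assume also that \eqref{E:entropy-condition} holds or that all $\theta_i$ vanish. Then the solution of \eqref{E:system} is global.
\end{theorem}

\begin{proof}
Let $s:=r(N+3)$ and let $\eta_*$ be as in Proposition~\ref{P:integrability}. If all $\theta_i$ vanish, \eqref{E:H} holds with $\eta=0$. Otherwise we take $\eta:=\theta_i/\log\lambda$, which is at most $\eta_*$ for large $\lambda$. Adding $\eta$ times \eqref{E:entropy-condition} to \eqref{E:triangular} gives \eqref{E:H}, with $2K$ in place of $K$.

Suppose that $\Tmax<\infty$ and shift the origin of time as before. We have $\|u(t)\|_{L^1(\Omega)}\lesssim1+\int_{\Omega_t}|u|$. This follows from \eqref{E:entropy} or, if all $\theta_i$ vanish, by integrating \eqref{E:triangular} and by induction on $i$. Gronwall's lemma then bounds $M_1$. Using \eqref{E:integrability} with $B=0$ and H\"older's inequality in the definition of $F$, we find
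\[
\|u\|^s_{L^s(\Omega_T)}\lesssim1+\int_0^T\|u\|^s_{L^s(\Omega_t)}\,dt
\]
uniformly in $T<\Tmax$. By Gronwall's lemma and \eqref{E:Holder}, $u$ is bounded, which is a contradiction.
\end{proof}

We compare these theorems with the closest earlier results before proving Proposition~\ref{P:integrability}.

\begin{remark}[Comparison with \cite{BDD} and \cite{Laamri}]
The reaction $b_1\mathcal S_1+\dots+b_k\mathcal S_k\rightleftharpoons\mathcal S_{k+1}+\mathcal S_{k+2}$ is treated in \cite{BDD} for $N\le4$. It is either quadratic, hence covered by \cite{FMT}, or it has $\sigma\ne0$. Theorem~\ref{T:main} thus removes the restriction on the dimension. For $\alpha\mathcal A+\beta\mathcal B\rightleftharpoons\gamma\mathcal C$ with general diffusivities and $\gamma<\alpha+\beta$, the result of \cite{Laamri} needs $\gamma<\frac{N+6}{N+2}$. Theorem~\ref{T:main} covers all $\gamma\ne\alpha+\beta$. It also covers reactions with several species and high order on both sides, like $4\,\mathrm{NH_3}+5\,\mathrm{O_2}\rightleftharpoons4\,\mathrm{NO}+6\,\mathrm{H_2O}$.
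\end{remark}

\begin{remark}[Comparison with \cite{Morgan} and \cite{BotheRolland}]
With $\theta_i=0$, condition \eqref{E:triangular} is the linear intermediate sum condition of \cite{Morgan}, where the diffusivities are constant. For diffusivities $d_i(u_i)$, Bothe and Rolland \cite{BotheRolland} treat $\mathcal A+\mathcal B\rightleftharpoons\mathcal C$ for $N\le9$, and networks of such reactions in lower dimensions. For bounded diffusivities, Theorem~\ref{T:general} covers these networks in every dimension. Indeed, assume that positive molecular weights $w_j$ are conserved and order the species by increasing weight. Each reaction then contributes to $\sum_{j\le i}w_jf_j$ either nothing or a term bounded above by a multiple of $|v|$.
\end{remark}

\begin{remark}[Open systems]
Theorem~\ref{T:general} applies to \eqref{E:mass-action} with $\sigma\ne0$ after adding constant inflows, linear outflows and first order conversions $\mathcal A_i\to\mathcal A_j$. These terms are affine, so \eqref{E:triangular} holds with $\theta_1=\nu_1/\sigma>0$ and the numbering and the $\theta_{ij}$ of Lemma~\ref{L:structure}. They preserve \eqref{E:entropy-condition}, because $\log v_j\le v_j$, $-v_i\log v_i\le1$ and $v_i\log(v_j/v_i)\le v_j$.
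\end{remark}

\subsection{Higher integrability}
\label{SS:integrability}

Here we prove Proposition~\ref{P:integrability}. Hidden constants depend only on $s,\Omega,n,\dlo,\dhi,\theta_{ij},\mu_j$. Let $\varepsilon\in(0,1)$, to be fixed below, and set $c:=\varepsilon/(4nC_1)$. We require $\eta_*\le\varepsilon/(8C_1)$ and define
\begin{equation}
\label{E:lambda0}
\lambda_0:=\lambda_*+A\Lambda(|u|)+\frac{8C_1M_0}{\varepsilon}+\frac Bc .
\end{equation}

First, we estimate one level set. Let $\lambda\ge\lambda_0$, fix $i$, and let $G=|g|+|h|$ be as in Lemma~\ref{L:pair}. The terms $M_0$ and $\eta_*\lambda$ contribute at most $\varepsilon\lambda/4$ to the right-hand side of \eqref{E:defect}. The same is true for the sum of those among $F,u_1,\dots,u_{i-1}$ that do not exceed $c\lambda$. Hence, on the set $\{G>\varepsilon\lambda\}$,
\[
G\le2C_1\Big(F\chi_{\{F>c\lambda\}}+\sum_{j<i}u_j\chi_{\{u_j>c\lambda\}}+\eta_*\lambda^{-1/2}|u|^{3/2}\chi_{\{|u|>\lambda\}}\Big).
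\]
Theorem~\ref{T:level} gives
\begin{equation}
\label{E:one-level}
\begin{split}
\lambda^2|\{u_i>A\lambda\}|\lesssim{}&\varepsilon^2\int_{\{u_i>\lambda/2\}}u_i^2+\int_{\{F>c\lambda\}}F^2\\
&+\sum_{j<i}\int_{\{u_j>c\lambda\}}u_j^2+\frac{\eta_*^2}{\lambda}\int_{\{|u|>\lambda\}}|u|^3 .
\end{split}
\end{equation}
Since $c\lambda\ge B$ and $c\le\frac12$, all sets in \eqref{E:one-level}, except the one involving $F$, are contained in $D$.

Second, we sum over the levels. The quantities $X_i:=\int_Du_i^s$ are finite and satisfy
\[
X_i\le(A\lambda_0)^s|D|+sA^s\int_{\lambda_0}^\infty\lambda^{s-1}|\{u_i>A\lambda\}|\,d\lambda .
\]
For $w\ge0$, $a>0$ and $k\in\{2,3\}$, Fubini's theorem shows that
\[
\int_0^\infty\lambda^{s-1-k}\int_{\{w>a\lambda\}}w^k\,d\lambda=\frac{a^{k-s}}{s-k}\int_{\Omega_T}w^s .
\]
We multiply \eqref{E:one-level} by $\lambda^{s-3}$, integrate over $\lambda\ge\lambda_0$, and apply this identity to $u_j\chi_D$, $|u|\chi_D$ and $F$. The result is
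\[
X_i\lesssim\lambda_0^s|D|+\varepsilon^2X_i+\varepsilon^{2-s}\Big(\|F\|^s_{L^s(\Omega_T)}+\sum_{j<i}X_j\Big)+\eta_*^2\sum_{j=1}^nX_j ,
\]
with a hidden constant independent of $\varepsilon$ and $\eta_*$. We fix $\varepsilon$ so that the second term on the right-hand side can be absorbed. Induction on $i$ then gives
\[
\sum_{i=1}^nX_i\lesssim\lambda_0^s|D|+\|F\|^s_{L^s(\Omega_T)}+\eta_*^2\sum_{j=1}^nX_j .
\]
We now fix $\eta_*$ so that the last term can be absorbed as well. Recalling \eqref{E:lambda0}, we arrive at
\begin{equation}
\label{E:almost}
\|u\|_{L^s(D)}\lesssim\big(\lambda_*+M_0+B+\Lambda(|u|)\big)|D|^{1/s}+\|F\|_{L^s(\Omega_T)} .
\end{equation}

Finally, we eliminate $\Lambda(|u|)$. We interpolate $L^2$ between $L^1$ and $L^s$ on time intervals of unit length and use that $|u|<B$ outside $D$. For every $\tau>0$, this gives
\[
\Lambda(|u|)\le\tau\big(\|u\|_{L^s(D)}+B|\Omega|^{1/s}\big)+C(\tau,s)M_1 .
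\]
We insert this into \eqref{E:almost} and choose $\tau$ small in terms of the upper bound for $|D|$. This proves \eqref{E:integrability}. \qed

\section{Convergence to equilibrium}
\label{S:equilibrium}

We return to the reaction \eqref{E:mass-action} and assume that no $u_{0,i}$ vanishes identically. Denote spatial means by a bar. Integrating \eqref{E:system} shows that $\overline u(t)$ stays in
\[
\Sigma:=\{\overline u_0+\xi\nu\mid\xi\in\R\}\cap[0,\infty)^n ,
\]
which is a segment or a half-line. On its relative interior, the function $\xi\mapsto\log(\overline u_0+\xi\nu)^\nu$ has positive derivative and takes all real values. Hence $R$ has exactly one zero $u^\infty$ there, and this zero is simple. If some species occurs on both sides of \eqref{E:reaction}, the endpoints of $\Sigma$ may be further zeros, the so-called boundary equilibria.

In the absence of boundary equilibria, exponential convergence of generalized solutions in $L^1(\Omega)$ is known for constant diffusivities \cite{FellnerTang,PSU}. The bound in Theorem~\ref{T:main} allows us to apply the entropy method of these works with the uniform norm, and to exclude the boundary equilibria as limits.

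\begin{theorem}[Exponential convergence]
\label{T:equilibrium}
Assume \eqref{E:mass-action} and \eqref{E:main-assumption}, and that no $u_{0,i}$ vanishes identically. There are $C,\omega>0$ such that
\[
\|u(t)-u^\infty\|_{L^\infty(\Omega)}\le Ce^{-\omega t}\qquad\text{for all }t\ge0 .
\]
\end{theorem}

\begin{proof}
In this proof the constants may depend on the solution. By Theorem~\ref{T:main} and \eqref{E:Holder}, $u$ is bounded and uniformly H\"older continuous on $\overline\Omega\times[1,\infty)$. Since $f_i(u)\ge-Cu_i$, the strong maximum principle shows that all components are positive for $t>0$. The relative entropy
\[
\mathcal H(t):=\sum_j\int_\Omega\Big(u_j\log\frac{u_j}{u_j^\infty}-u_j+u_j^\infty\Big)\ge0
\]
satisfies
\[
-\mathcal H'=\sum_j\int_\Omega d_j(u_j)\frac{|\nabla u_j|^2}{u_j}+\int_\Omega R(u)\log\frac{k_+u^\alpha}{k_-u^\beta}\gtrsim\|\nabla u\|^2_{L^2(\Omega)}+\|R(u)\|^2_{L^2(\Omega)} .
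\]
Here we used the boundedness of $u$ and $(a-b)\log(a/b)\ge(a-b)^2/\max\{a,b\}$. Poincar\'e's inequality and the local Lipschitz continuity of $R$ imply
\begin{equation}
\label{E:dissipation}
-\mathcal H'\gtrsim\|u-\overline u\|^2_{L^2(\Omega)}+R(\overline u)^2 .
\end{equation}
The right-hand side is therefore integrable on $(1,\infty)$. It is also uniformly continuous, so it tends to zero. As $R$ has at most three zeros in $\Sigma$, the mean $\overline u(t)$ converges to one of them, say $u^*$. By the H\"older bound, $u(t)\to u^*$ uniformly.

Suppose that $u^*$ is an endpoint of $\Sigma$ and let $I:=\{i\mid u_i^*=0\}\neq\emptyset$. Since $\overline u_0$ has positive components, the numbers $\nu_i$ with $i\in I$ are nonzero and have the same sign. Exchanging the two sides of the reaction if necessary, we may assume that they are positive. Then $u(t)^\nu\to0$ uniformly, and thus $R(u)=k_-u^\alpha(\kappa-u^\nu)>0$ for large $t$. For $i\in I$, the positive function $\overline u_i$ is then eventually increasing, which contradicts $\overline u_i\to0$. Hence $u^*=u^\infty$.

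For large $t$ we now have $\mathcal H\eqsim\|u-u^\infty\|^2_{L^2(\Omega)}$. Since the zero is simple, we also have $|R(\overline u)|\gtrsim\|\overline u-u^\infty\|_{L^2(\Omega)}$. Thus \eqref{E:dissipation} gives $-\mathcal H'\gtrsim\mathcal H$, and so exponential convergence in $L^2(\Omega)$. Interpolation with the H\"older bound completes the proof.
\end{proof}

\section{Conclusions and outlook}

A reversible reaction that changes the number of molecules cannot produce blow-up, whatever its order, the dimension and the ratios of the diffusivities. At high concentrations the entropy makes such a reaction almost irreversible, and the two-field formulation is stable under the remaining defect.

For $\sigma=0$, the quantity $L$ in \eqref{E:sign} does not grow with the level, and the smallness has to come from the equilibrium constant. Superquadratic reactions with $\sigma=0$ and $\kappa\in[\kappa_*^{-1},\kappa_*]$ are therefore not covered. The same is true for networks of several independent reactions of high order that violate \eqref{E:triangular}. Since our integral bounds do not depend on the speed of the reaction, they may also be useful in the study of fast reaction limits.

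\end{document}
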